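\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[hmargin=1.2in,vmargin=1.2in]{geometry}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cD{{\mathcal D}}
\def\cO{{\mathcal O}}
\def\ov{\overline}
\def\adeg{\widehat{\deg}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Bounded root conductor]{Absolutely simple abelian varieties of every dimension with bounded root conductor}
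\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how small the conductor of an absolutely simple abelian variety over $\Q$ can be when its dimension is large.

Let $N_g$ be the least such conductor in dimension $g$. Mestre deduced $N_g>10^g$ from the standard conjectures on $L$-functions, while the classical families give only $\log N_g=O(g\log g)$. We prove unconditionally that $N_g\le C^g$ for every $g$, with an absolute constant $C$. Thus Mestre's bound has the right order of growth even for absolutely simple varieties. The varieties that we construct are principally polarized, have geometric endomorphism ring $\Z$, and have maximal Galois action on their $\ell$-torsion for almost all primes $\ell$.
\end{abstract}

\maketitle

\section{Introduction}
Let $A$ be an abelian variety of dimension $g\ge1$ over $\Q$. Its conductor
$$N_A=\prod_p p^{f_p(A)}$$
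measures the ramification of the Galois representations attached to $A$, and we call $N_A^{1/g}$ the root conductor of $A$.

The conductor plays the same role for abelian varieties as the discriminant does for number fields. The counterpart of Minkowski's theorem is the inequality $N_A>1$, due to Fontaine \cite{Fo85} and, independently, Abrashkin. The counterpart of Odlyzko's bounds is Mestre's inequality \cite{Me86}
\begin{equation}\label{mestre}
N_A>10^g,
\end{equation}
which holds if the $L$-function of $A$ has the conjectured analytic continuation and functional equation. For number fields, Golod and Shafarevich \cite{GS64} showed that an exponential lower bound is best possible. The powers of an elliptic curve show the same for \eqref{mestre}, but only for a trivial reason. Weil restrictions of an elliptic curve from the layers of a class field tower also have bounded root conductor, and over $\ov\Q$ they are again powers of an elliptic curve. To exclude such examples, put
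$$N_g=\min\{N_A:\ A/\Q \text{ is absolutely simple of dimension } g\}.$$

The usual sources of absolutely simple varieties do not come close to \eqref{mestre}. The variety of dimension $g$ attached to a newform of level $M$ has conductor $M^g$, and $M$ is at least a fixed positive power of $g$. The Jacobian of $y^2=x^{2g+1}-x-1$ is absolutely simple by a theorem of Zarhin \cite{Za00}. Its discriminant, together with the bound of \cite{BK94} at the prime $2$, gives
$$\log N_g=O(g\log g).$$
We have found no upper bound of smaller order in the literature. So the following question remains.

\begin{problem}
Does $N_g$ grow only exponentially? In other words, is the quantity
$$\mathcal N=\limsup_{g\to\infty}N_g^{1/g}$$
finite?
\end{problem}

We prove that $\mathcal N<\infty$. More precisely, there is a constant $C$ such that, for \emph{every} $g\ge1$, some principally polarized abelian variety $A/\Q$ of dimension $g$ satisfies
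$$\End(A_{\ov\Q})=\Z\quad\text{and}\quad N_A\le C^g$$
(Theorem \ref{main}). No conjecture is used for this upper bound. Under the hypotheses of \eqref{mestre}, it follows that $\log N_g$ has exact order $g$. We make no attempt to compute $C$.

Our varieties are isogenous to Prym varieties of double covers $y^2=s$ of a curve $Y$, where $Y$ is the generic fibre of a layer in an infinite \'etale tower of arithmetic surfaces. Such towers were recently constructed from the Golod--Shafarevich inequality by Chenal \cite{Ch26} and by Keller and Pagano \cite{KP26}. We need a tower with some extra properties, so we give a construction of the same kind. The tower alone does not solve the problem: its Jacobians are not simple, and the dimensions of their simple factors are unknown. The branch divisor is what allows us to reach every dimension. The main point is to find a section $s$ in a prescribed congruence class whose mean square is bounded independently of the layer. For this we combine Soul\'e's method for bounding extension classes from below \cite{So94,So04} with a bound for covering radii that follows from the work of Regev and Stephens-Davidowitz \cite{RS24} and of Klartag and Lehec \cite{KL25}. The congruence class is chosen by class field theory and the Chebotarev Density Theorem on a few fibres. As in Zarhin's work \cite{Za00}, it forces a large Galois action on the $2$-torsion. This action does not rule out a small isogeny factor, which we exclude by a further congruence modulo the square of a prime. Obstructions to lifting have been used in a similar way for Picard groups by Elsenhans and Jahnel \cite{EJ11}.

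Section 2 collects what we need about conductors, arithmetic surfaces, lattices, places in divisor classes and Prym varieties. In Section 3 we build the tower and find small sections on its layers. Section 4 treats the conductors and the endomorphisms of the resulting Prym varieties and ends with the bound on $N_g$.

\section{Preliminaries}
We write $G_\Q=\Gal(\ov\Q/\Q)$, and $J_Y$ denotes the Jacobian of a curve $Y$. Tensor products of line bundles are written additively.

\subsection{Conductors}\label{conductors}
Let $A/\Q$ be an abelian variety of dimension $g$. Let $t_p$ and $u_p$ be the toric and unipotent ranks of the fibre at $p$ of its N\'eron model. Then
\begin{equation}\label{fp}
f_p(A)=t_p+2u_p+\Sw_p(A[\ell])
\end{equation}
for any prime $\ell\ne p$, where $\Sw_p$ is the Swan conductor (see \cite{BK94}). All terms are isogeny invariants, and $t_p+2u_p\le 2g$. The Swan conductor is additive in exact sequences. If $D$ is a finite \'etale $\Q$-scheme, then by the conductor-discriminant formula the Swan conductor of the permutation module $\F_\ell^{D(\ov\Q)}$ is at most the $p$-adic valuation of the discriminant of any order in the coordinate ring of $D$.

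\subsection{Hermitian bundles on arithmetic surfaces}
By an arithmetic surface we mean a regular integral scheme $\cY$ of dimension two, projective and flat over $\Z$, with geometrically connected generic fibre $Y$. Metrics are smooth and invariant under complex conjugation. The degree of a line bundle is its degree on $Y$. For hermitian line bundles $\ov H,\ov N$ and a nonzero section $s$ of $N$, the intersection number is
\begin{equation}\label{intersection}
\ov H\cdot\ov N=\adeg(\ov H|_{\dv s})-\int_{Y(\C)}\log|s|\;c_1(\ov H).
\end{equation}
Let $\ov F$ be the trivial bundle with $|1|=\exp(-1)$. Thus $\ov H\cdot\ov F=\deg H$ and $\ov F^2=0$. We call $\ov H$ nef if $c_1(\ov H)\ge0$ and $\ov H$ has non-negative arithmetic degree on every integral curve in $\cY$, vertical or horizontal.

\begin{proposition}\label{arakelov}
Let $\ov H,\ov N$ be hermitian line bundles and let $\ov E$ be a hermitian bundle of rank two on $\cY$.
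\begin{itemize}
\item[\rm(i)] If $\ov H$ is nef, then $\ov H^2\ge0$. If moreover $N$ has a nonzero section with $|s|\le1$ everywhere, then $\ov H\cdot\ov N\ge0$.
\item[\rm(ii)] If $\deg N=0$, then $\ov N^2\le0$.
\item[\rm(iii)] If $E$ is semistable on $Y_{\ov\Q}$, then $\widehat c_1(\ov E)^2\le4\,\widehat c_2(\ov E)$.
\item[\rm(iv)] Let $0\to L_1\to E\to L_2\otimes I_Z\to0$ be exact, where $L_1,L_2$ are line bundles with the induced metrics and $Z$ is a finite subscheme. Let $\alpha$ be the $(0,1)$-form obtained by applying $\ov\partial$ to the orthogonal splitting. Then $\widehat c_1(\ov E)=\ov L_1+\ov L_2$ and
$$\widehat c_2(\ov E)=\ov L_1\cdot\ov L_2+\log\#H^0(\cO_Z)+\kappa\|\alpha\|_{L^2}^2,$$
where $\kappa>0$ is an absolute constant.
\end{itemize}
\end{proposition}
For (i) see \cite{Zh92,Mo14}. Part (ii) is the arithmetic Hodge index theorem of Faltings and Hriljac, in the form for arbitrary metrics \cite{Mo96}. Part (iii) is the arithmetic Bogomolov inequality of Miyaoka, Moriwaki and Soul\'e. For (iii) and (iv) see \cite{Mo94,So94}.

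\subsection{Euclidean lattices}
For a lattice $\Lambda$ of rank $w\ge1$, let $\cov(\Lambda)$ be its covering radius and let $\delta(\Lambda)$ be the $w$-th root of its covolume. We call $\Lambda$ semistable if $\delta(\Lambda')\ge\delta(\Lambda)$ for all nonzero sublattices $\Lambda'$. The dual of a semistable lattice is semistable. Every lattice has a canonical filtration whose successive quotients $\Lambda_1,\dots,\Lambda_r$ are semistable and satisfy $\delta(\Lambda_1)<\dots<\delta(\Lambda_r)$. Rounding in one quotient at a time gives
\begin{equation}\label{rounding}
\cov(\Lambda)^2\le\sum_i\cov(\Lambda_i)^2.
\end{equation}

\begin{proposition}\label{stable}
There is an absolute constant $C_0$ such that every semistable lattice $\Lambda$ of rank $w$ satisfies $\cov(\Lambda)\le C_0\sqrt w\,\delta(\Lambda)$.
\end{proposition}
This is \cite[Theorem 6.7]{RS24}, where the constant is expressed through the isotropic constants of convex bodies, combined with the theorem of \cite{KL25} that isotropic constants are bounded.

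\subsection{Places in divisor classes}
We need an explicit form of the Chebotarev Density Theorem for the Hilbert class field of a function field.

\begin{lemma}\label{chebotarev}
Let $Y$ be a smooth projective geometrically connected curve of genus $h\ge2$ over $\F_p$, with $p\ge3$. Then every divisor class of degree $d\ge8h$ contains a place.
\end{lemma}
\begin{proof}
Extend the characters $\chi$ of $\Pic^0(Y)$ to $\Pic(Y)$ by making them trivial on a fixed class of degree one, and put
$$\psi(\chi)=\sum_{\deg x\mid d}\deg x\cdot\chi(x)^{d/\deg x},$$
where $x$ runs over places. By class field theory and Weil's theorem \cite[Chapter 9]{Ro02}, we have $\psi(1)\ge p^d-2hp^{d/2}$, and $|\psi(\chi)|\le2hp^{d/2}$ for $\chi\ne1$. Also $\#\Pic^0(Y)\le(1+\sqrt p)^{2h}\le p^{2h}$. By orthogonality, the sum of $\deg x$ over the places with $(d/\deg x)x$ in the given class is at least $p^{d-2h}-2hp^{d/2}$. The places of degree less than $d$ contribute at most
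$$\sum_{e\le d/2}\#Y(\F_{p^e})\le(3h+3)p^{d/2}.$$
Since $p^{d/2-2h}\ge9^h>5h+3$, a place of degree $d$ remains.
\end{proof}

\subsection{Prym varieties}\label{prym}
Let $Y$ be a smooth projective geometrically connected curve of genus $h$ over $\Q$ or over a finite field of odd order. Let $M$ be a line bundle of degree $k\ge3$, and let $s$ be a section of $2M$ with reduced divisor $D$. The equation $y^2=s$ defines a double cover $\varphi:C_s\to Y$. Its Prym variety $P_s\subseteq J_{C_s}$ has dimension $h-1+k$, and $J_{C_s}$ is isogenous to $J_Y\times P_s$. The polarization induced on $P_s$ has kernel $P_s\cap\varphi^*J_Y\subseteq\varphi^*J_Y[2]$.

Let $V_D$ be the space of $\F_2$-valued functions with sum zero on the geometric points of $D$, modulo the constants. It has dimension $2k-2$ and is absolutely irreducible under the alternating group $A_{2k}$ \cite{Mor80}.

\begin{lemma}\label{twotorsion}
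The Galois modules $P_s[2]$ and $J_Y[2]\oplus V_D$ have the same composition factors.
\end{lemma}
\begin{proof}
Let $j$ be the inclusion of $Y\setminus D$ in $Y$. Take Euler characteristics in the exact sequence $0\to\F_2\to\varphi_*\F_2\to j_!\F_2\to0$ of \'etale sheaves. In the Grothendieck group of Galois modules we get
$$[J_{C_s}[2]]=2[J_Y[2]]+[\F_2^D]-2[\F_2]=2[J_Y[2]]+[V_D].$$
The composition factors of the $2$-torsion are invariant under isogeny, so the left side equals $[J_Y[2]]+[P_s[2]]$.
\end{proof}

\section{Small sections in an \'etale tower of arithmetic surfaces}
In this section we show that, on the layers of a suitable tower, every congruence class of sections to a fixed modulus contains a small section. We then bound the discriminant of the divisor of such a section.

\subsection{Construction of the tower}
We use the Golod--Shafarevich inequality in Vinberg's form. Suppose that a pro-$2$ group has $d$ generators and relations of depths $e_1,e_2,\ldots\ge2$ in the Zassenhaus filtration. If $1-dt+\sum_it^{e_i}<0$ for some $0<t<1$, then the group is infinite (see \cite{HMR21}). The device of imposing high powers as additional relations is taken from Hajir, Maire and Ramakrishna \cite{HMR21}.

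\begin{proposition}\label{tower}
There are a finite set $S\ni2$ of primes, an arithmetic surface $\cX$ of genus $\gamma\ge2$ with a section $\sigma$, and arithmetic surfaces $\cY_j$ finite \'etale of degree $2^j$ over $\cX$ for all $j\ge0$, with the following properties.
\begin{itemize}
\item[\rm(i)] $\cY_j$ is smooth over the primes outside $S$.
\item[\rm(ii)] The preimage of $\sigma$ in $\cY_j$ is a disjoint union of $2^j$ sections.
\item[\rm(iii)] The fibre of $\cY_j$ at $2$ is a reduced nodal curve. Its components are isomorphic to $\PP^1_{\F_2}$ and its nodes are $\F_2$-rational.
\item[\rm(iv)] $G_\Q$ acts on the $2$-torsion of the Jacobian of the generic fibre of $\cY_j$ through a $2$-group.
\end{itemize}
\end{proposition}
\begin{proof}
Let $R=2^r$ be large, and let $X_0$ be the hyperelliptic curve
$$y^2=\prod_{a=0}^{R-1}\big((x-a)^2-4R^2\big)$$
of genus $d=R-1$. Let $b\in X_0(\Q)$ be a point at infinity, and let $S$ be the set of primes up to $5R$. The roots $a\pm2R$ are distinct integers that differ by less than $5R$. Hence $X_0$ has good reduction outside $S$, and $G_\Q$ acts trivially on $J_{X_0}[2]$. Since $|S|=o(R)$, we may fix $R$ with $|S|+1\le d/16$.

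\emph{A model at $2$.} Blow up $\PP^1_{\Z_{(2)}}$ to obtain the model $\mathcal P$ whose special fibre is the tree of lines corresponding to the discs $a+2^i\Z_2$ with $a\in\Z$ and $0\le i<r$. The sections $x=a$, $0\le a<R$, are disjoint and lie in the smooth locus. Let $\Sigma$ be their sum, and let $u$ be the canonical section of $\cO(\Sigma)$. The function $w_a=2^{r-1}/(x-a)$ is regular on $\mathcal P$ apart from a simple pole along $x=a$. Up to a square, the polynomial defining $X_0$ is $\prod_a(1-16w_a^2)$. As a section of $\cO(2\Sigma)$ this product has the form $u^2+16v$. So the curve $z^2+uz=4v$ in the total space of $\cO(\Sigma)$ is a model of $X_0$. Its special fibre $z(z+u)=0$ consists of two copies of the tree, meeting transversally at $R$ rational points. Resolving the singularities inserts chains of projective lines. We obtain a regular model whose special fibre is as in (iii) and whose dual graph has first Betti number $d$. Extend it to a regular projective model $\cX_0$ over $\Z$ that is smooth outside $S$ and whose reduced fibres have normal crossings \cite[Chapters 8--10]{Li02}.

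\emph{The group.} Let $\Pi$ be the maximal pro-$2$ quotient of $\pi_1(X_{0,\ov\Q},b)$, with generators $x_1,\dots,x_{2d}$. Through the point $b$, the group $G_\Q$ acts on $\Pi$. The action is trivial on the Frattini quotient $J_{X_0}[2]$, so it factors through a pro-$2$ group. It is unramified outside $S$ by the specialization theorem \cite[Expos\'e X]{SGA1}. By Kummer theory, the image of $G_\Q$ is therefore generated by $|S|+1$ elements $\tau_l$.

A finite covering of the dual graph at $2$ defines a finite \'etale cover of the special fibre, and this lifts uniquely to $\cX_{0,\Z_2}$. The point $b$ splits completely in the lift. If the graph covering is connected, then the generic fibre of the lift is geometrically connected. After fixing an embedding $\ov\Q\subset\ov\Q_2$, we thus obtain a surjection $\theta$ from $\Pi$ to the free pro-$2$ group $\Gamma$ of rank $d$. Let $G_1$ be the quotient of $\Gamma$ by the relations $\theta(\tau_l(x_i)x_i^{-1})$. There are at most $2d(|S|+1)\le d^2/8$ of them, and they lie in the Frattini subgroup. The map $\Pi\to G_1$ is $G_\Q$-invariant, so it extends to a homomorphism
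$$\pi_1(X_0,b)=\pi_1(X_{0,\ov\Q},b)\rtimes G_\Q\longrightarrow G_1$$
that is trivial on $G_\Q$.

Let $E$ run over the components of the fibres of $\cX_0$ at the odd primes in $S$, and let $e$ be their number. The inertia group along $E$ in $G_1$ is tame, so it is generated by one element $\iota_E$. Let $G$ be the quotient of $G_1$ by the relations $\iota_E^{2^\nu}$. For $t=2/d$ and large $\nu$ we have
$$1-dt+\frac{d^2}8t^2+et^{2^\nu}=-\frac12+et^{2^\nu}<0.$$
Hence $G$ is infinite.

\emph{The covers.} An open normal subgroup $U$ of $G$ defines a geometrically connected \'etale cover $X_U\to X_0$ in which $b$ splits completely. Let $\cX_U$ be the normalization of $\cX_0$ in $X_U$. Over $\Z_2$ it is the cover defined by a graph covering, because the two homomorphisms to $G/U$ agree on the geometric fundamental group and are trivial on the section $b$. For $p\notin S$, the same comparison over the strict henselization of $\Z_p$, together with the specialization theorem, shows that $\cX_U\to\cX_0$ is \'etale above $p$.

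At any other point of $\cX_0$, Abhyankar's Lemma \cite[Expos\'e XIII]{SGA1} shows that the inertia group in $G$ is abelian and generated by at most two conjugates of the $\iota_E$. So the inertia groups are finite, and they fall into finitely many conjugacy classes. Choose an open normal subgroup $U_0$ meeting all of them trivially, and open normal subgroups $U_j\subseteq U_0$ of $G$ with $[U_0:U_j]=2^j$. Then $\cX_{U_j}\to\cX_{U_0}$ is \'etale.

Let $\cX$ be a resolution of $\cX_{U_0}$ that is an isomorphism over the regular locus. Let $\cY_j$ be the pullback of $\cX_{U_j}$ to $\cX$, and let $\sigma$ be the closure of a point above $b$. Properties (i)--(iii) hold by construction. The module in (iv) is the Frattini quotient of the preimage of $U_j$ in $\Pi$, and $G_\Q$ acts on $\Pi$ through a pro-$2$ group.
\end{proof}

\subsection{Choosing a layer and a line bundle}\label{layer}
We fix the tower, three distinct primes $p_1,p_2,p_3\notin S$, and the following data on $\cX$, whose generic fibre we denote by $X$. Let $\mu$ be a conjugation-invariant area measure on $X(\C)$ with smooth positive density. It defines a metric on the relative dualizing sheaf $\omega$. Metrize $\cO(\sigma)$ so that its canonical section has norm at most $1$, with equality outside a compact subset of a conjugation-stable open disc $\Omega$ around $\sigma(\C)$.

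Let $\ov H_0$ be a very ample line bundle with a Fubini--Study metric, scaled so that it is generated by sections of norm less than $1$. For any $\ov B$ and all large $a$, the bundle $a\ov H_0+\ov B$ is positively curved and generated by sections of norm less than $1$, hence nef. For $t=a\deg H_0+a'$ with $0\le a'<\deg H_0$, put $\ov B_t=a\ov H_0+a'\ov{\cO}(\sigma)$. This bundle has degree $t$. Fix $t_0\ge100\gamma$ so large that, for all $t\ge t_0$ and $\epsilon\in\{0,1\}$, the bundles
\begin{equation}\label{basenef}
2\ov B_t+2\epsilon\ov{\cO}(\sigma)-\ov\omega-\ov F\quad\text{and}\quad2\ov B_t+2\epsilon\ov{\cO}(\sigma)+\ov\omega
\end{equation}
are nef, and $B_t$ has degree at least $2$ on every component of the fibre at $2$. From now on, the constants implied by $\ll$ and $\gg$ depend only on these choices.

Let $g$ be a large integer. Let $m=2^j$ be the largest power of $2$ with $g/m\ge t_0+\gamma-1$, and write
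$$g=(t+\gamma-1)m+i,\qquad0\le i<m.$$
Then $t_0\le t\le3t_0$. Put $\cY=\cY_j$, with generic fibre $Y$, fibres $Y_p$, and projection $\pi:\cY\to\cX$. We keep the names $\mu$ and $\ov\omega$ for the pullbacks to $\cY$. Since $\pi$ is \'etale, $\omega$ is also the dualizing sheaf of $\cY$.

Let $\sigma_1,\dots,\sigma_m$ be the sections above $\sigma$. On the lift of $\Omega$ around $\sigma_l(\C)$, give the canonical section of $\cO(\sigma_l)$ the norm pulled back from $\Omega$. Give it norm $1$ elsewhere. Define
$$\ov M=\pi^*\ov B_t+\sum_{l=1}^i\ov{\cO}(\sigma_l),\qquad\ov L=2\ov M-\ov\omega,\qquad\ov H=2\ov M+\ov\omega.$$
The genus of $Y$ is $h=(\gamma-1)m+1$, and $M$ has degree $k=tm+i$. Thus
\begin{equation}\label{numerics}
g=h-1+k,\qquad k\ge100h.
\end{equation}

\begin{lemma}\label{nef}
The bundles $\ov L-\ov F$ and $\ov H$ are nef. Moreover, $c_1(\ov H)\ll\mu$ and $|\ov H\cdot\ov M|\ll g$.
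\end{lemma}
\begin{proof}
Each of the two bundles has the form $\pi^*\ov B+2\sum_{l\le i}\ov{\cO}(\sigma_l)$, where $\ov B$ and $\ov B+2\ov{\cO}(\sigma)$ are nef by \eqref{basenef}. Its curvature is locally the pullback of the curvature of one of these two bundles. On $\sigma_l$ with $l\le i$, its degree is that of $\ov B+2\ov{\cO}(\sigma)$ on $\sigma$. On any other integral curve, both $\pi^*\ov B$ and the bundles $\ov{\cO}(\sigma_l)$ with $l\le i$ have non-negative degree. This proves nefness. It also proves the bound on $c_1(\ov H)$, because $t$ is bounded.

The sections $\sigma_l$ are disjoint, and so are the discs around them. Hence \eqref{intersection} gives $\ov{\cO}(\sigma_l)\cdot\ov{\cO}(\sigma_{l'})=0$ for $l\ne l'$, as well as $\ov{\cO}(\sigma_l)^2=\ov{\cO}(\sigma)^2$ and $\pi^*\ov B\cdot\ov{\cO}(\sigma_l)=\ov B\cdot\ov{\cO}(\sigma)$. Together with $\pi^*\ov B\cdot\pi^*\ov B_t=m\,\ov B\cdot\ov B_t$, this yields $|\ov H\cdot\ov M|\ll m\le g$.
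\end{proof}

\subsection{The covering radius}
Consider the lattice
$$\Lambda=H^0(\cY,2M),\qquad\|s\|^2=\int_{Y(\C)}|s|^2\,d\mu.$$
Put $\lambda=\deg L=2k-2h+2$. The rank of $\Lambda$ is $\lambda+h-1\le3\lambda/2$. For $p\notin S$ we have $\Lambda/p\Lambda=H^0(Y_p,2M)$, because $H^1(Y_p,2M)=0$.

Let $e$ be a linear form on the sections of $2M$ over $Y$, or over $Y_p$ with $p\notin S$. We say that an effective divisor $Z$ on this curve \emph{supports} $e$ if $e$ vanishes on $H^0(2M-Z)$. Let $\rho(e)$ be the least degree of such a divisor. The next lemma follows Soul\'e's argument in \cite{So94,So04}.

\begin{lemma}\label{soule}
Every $e$ in the dual lattice $\Lambda^*$ satisfies $\|e\|^2\gg\min\{\rho(e),\lambda/2\}$.
\end{lemma}
\begin{proof}
By Grothendieck duality, $e$ lifts to a class in $H^1(\cY,-L)$, that is, to an extension
$$0\to\cO\to E\to L\to0.$$
Choose a smooth splitting over $Y(\C)$ whose $\ov\partial$ is the harmonic representative of this class, and give $E$ the corresponding direct sum metric. Serre duality is an isometry up to an absolute factor. So Proposition \ref{arakelov}(iv) gives $\widehat c_1(\ov E)=\ov L$ and $\widehat c_2(\ov E)=\kappa'\|e\|^2$, with an absolute constant $\kappa'>0$. Since $\ov L-\ov F$ is nef, we have $\ov L^2\ge2\lambda$. If $E$ is semistable on $Y_{\ov\Q}$, then $\kappa'\|e\|^2\ge\lambda/2$ by Proposition \ref{arakelov}(iii).

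Otherwise the maximal destabilizing subbundle is defined over $\Q$. Saturating it on $\cY$ gives a sequence as in Proposition \ref{arakelov}(iv), with $d:=\deg L_2<\lambda/2$. As $\deg L_1>0$, the maps $L_1\to L$ and $\cO\to L_2$ are nonzero. On $Y$, the first map identifies $L_1$ with $L-Z$ for an effective divisor $Z$ of degree $d$, and the extension splits over $L-Z$. By Serre duality $Z$ supports $e$, so $d\ge\rho(e)$.

The second map gives a section of $L_2$ of norm at most $1$. Hence $(\ov L-\ov F)\cdot\ov L_2\ge0$, that is, $\ov L\cdot\ov L_2\ge d$. Proposition \ref{arakelov}(ii), applied to $\lambda\ov L_2-d\ov L$, gives
$$\ov L_2^2\le\frac{2d}{\lambda}\,\ov L\cdot\ov L_2-\frac{d^2}{\lambda^2}\,\ov L^2.$$
Therefore
\begin{align*}
\kappa'\|e\|^2\ge(\ov L-\ov L_2)\cdot\ov L_2&\ge\Big(1-\frac{2d}\lambda\Big)\ov L\cdot\ov L_2+\frac{d^2}{\lambda^2}\,\ov L^2\\
&\ge\Big(1-\frac{2d}\lambda\Big)d+\frac{2d^2}\lambda=d\ge\rho(e).\qedhere
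\end{align*}
\end{proof}

We also need an elementary finite field substitute for Voisin's theorem on linear subspaces of secant varieties \cite[Theorem 1]{So04}.

\begin{lemma}\label{secant}
Let $p\notin S$. Every subspace $W\subseteq H^0(Y_p,2M)^*$ of dimension $w$ contains an element $e$ with $\rho(e)\ge w/5$.
\end{lemma}
\begin{proof}
Let $r$ be the maximum of $\rho$ on $W$. As $w\le3\lambda/2$, we may assume that $3r<\lambda$. Suppose that $Z$ and $Z'$ support $e$ and that $\deg\max(Z,Z')<\lambda$. Then $H^1(2M-\max(Z,Z'))=0$, so
$$H^0(2M-Z)+H^0(2M-Z')=H^0(2M-\min(Z,Z')).$$
Thus $\min(Z,Z')$ supports $e$. It follows that each $e\in W$ has a unique supporting divisor $Z(e)$ of least degree, and that $Z(e)\le Z$ for every supporting divisor $Z$ of degree at most $2r$. In particular, $Z(e+e')\le\max(Z(e),Z(e'))$.

Put $Z_W=\max_{e\in W}Z(e)$. For a place $x$ in the support of $Z_W$, the elements $e$ with $v_x(Z(e))<v_x(Z_W)$ form a proper subspace of $W$, so they make up at most half of $W$. Averaging $\deg Z(e)$ over $W$ gives $r\ge\frac12\deg Z_W$. Since $Z_W$ supports every element of $W$, we have $w\le\deg Z_W\le2r$.
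\end{proof}

\begin{proposition}\label{small}
For every integer $Q\ge1$, each class in $\Lambda/Q\Lambda$ contains a section $s$ with $\|s\|^2\ll Q^2g$.
\end{proposition}
\begin{proof}
It suffices to prove that $\cov(\Lambda)^2\ll g$. Let $\Lambda_1,\dots,\Lambda_r$ be the quotients of the canonical filtration of $\Lambda$. Then $W=\Lambda_r^*$ is a saturated semistable sublattice of $\Lambda^*$. Let $w$ be its rank, and put $p=p_1$. By Lemma \ref{secant}, there is $e_0\in W$ whose reduction $\ov e_0$ modulo $p$ satisfies $\rho(\ov e_0)\ge w/5$.

Let $e\in e_0+pW$, and suppose that a divisor $Z$ of degree less than $\lambda$ supports $e$. Let $Z_p$ be the reduction of its closure. Then $H^1(Y_p,2M-Z_p)=0$, so every section of $2M-Z_p$ lifts to a section vanishing on $Z$. Hence $Z_p$ supports $\ov e_0$, and $\deg Z\ge w/5$. Since also $\lambda/2\ge w/5$, Lemma \ref{soule} gives $\|e\|^2\gg w$ for all $e\in e_0+pW$.

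The point $e_0/p$ therefore shows that $\cov(W)\gg\sqrt w$. By Proposition \ref{stable} we get $\delta(W)\gg1$. Consequently $\delta(\Lambda_l)\le\delta(\Lambda_r)=\delta(W)^{-1}\ll1$ for every $l$. Applying Proposition \ref{stable} to each $\Lambda_l$ and using \eqref{rounding}, we obtain $\cov(\Lambda)^2\ll\operatorname{rank}\Lambda\ll g$.
\end{proof}

\subsection{The discriminant of a small section}
Let $s\in\Lambda$ be nonzero with reduced divisor $D$ on $Y$. The closure $\cD$ of $D$ in $\cY$ is the spectrum of an order $\cO_\cD$. We write $\Delta(s)$ for the absolute value of its discriminant.

\begin{proposition}\label{disc}
We have $\log\Delta(s)\ll g+\|s\|^2$.
\end{proposition}
\begin{proof}
Write $\dv s=\cD+\mathcal V$, with $\mathcal V$ vertical and effective. Adjunction identifies $\operatorname{Hom}(\cO_\cD,\Z)$ with $(H-\mathcal V)|_\cD$. Under this identification the trace corresponds to the derivative $ds$ of $s$ along $D$. The trace generates a submodule of index $\Delta(s)$. Since $\mathcal V\cdot\cD\ge0$, we get
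\begin{equation}\label{adjunction}
\log\Delta(s)\le\adeg(\ov H|_\cD)+\sum_{x\in D(\C)}\log|ds(x)|.
\end{equation}
By \eqref{intersection}, Lemma \ref{nef} and the inequality $\log|s|\le|s|^2$, the first term is at most
$$2\ov H\cdot\ov M+\int_{Y(\C)}|s|^2c_1(\ov H)\ll g+\|s\|^2.$$

For the second term, fix finitely many coordinate discs $\{|z|<3\}$ in $X(\C)$ such that the smaller discs $\{|z|\le1/4\}$ cover $X(\C)$. Take them so small that each one either lies in $\Omega$ or misses the set where the canonical section of $\cO(\sigma)$ has norm different from $1$. Each disc has $m$ disjoint lifts to $Y(\C)$. On a lift, $2\ov M$ is isometric to the pullback of $2\ov B_t$ or of $2\ov B_t+2\ov{\cO}(\sigma)$. So it has a holomorphic frame whose norm on $\{|z|\le2\}$ lies between two fixed positive constants. Let $f$ be the function representing $s$ in this frame, and put $\beta=\max_{|z|\le1}|f|$. The mean value inequality gives
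$$\beta^2\ll\int_{|z|\le2}|s|^2\,d\mu.$$

Assign each point of $D(\C)$ to one lifted small disc containing it. Let $z_1,\dots,z_\nu$ be the points assigned to a given disc. Dividing $f$ by the Blaschke product with these zeros and applying the maximum principle, we find
$$|f'(z_a)|\le\frac{\beta}{1-|z_a|^2}\prod_{b\ne a}\Big|\frac{z_a-z_b}{1-\ov z_bz_a}\Big|\le2\beta\Big(\frac23\Big)^{\nu-1}.$$
So these points contribute at most $\nu\log(c\beta)-\nu^2\log(3/2)$ to \eqref{adjunction}, with a fixed constant $c$. Whatever $\nu$ is, this is at most a constant times $1+\beta^2$. Summing over the $O(m)$ lifted discs bounds the second term by $O(m+\|s\|^2)$.
\end{proof}

\section{Growth of the least conductor}
In this section we choose a congruence class of sections $s$ for which $P_s$ is absolutely simple and has conductor controlled by $\Delta(s)$. We keep the notation of Subsection \ref{layer}. By \eqref{numerics}, the variety $P_s$ has dimension exactly $g$.

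\subsection{The conductor of the Prym variety}
We first single out a section at the prime $2$.

\begin{lemma}\label{attwo}
There is $u\in H^0(\cY,M)$ whose restriction to $Y_2$ has finitely many zeros, all of them simple and away from the nodes.
\end{lemma}
\begin{proof}
On each component $\PP^1_{\F_2}$ of $Y_2$, the bundle $M$ has degree at least $2$. Choose a section on this component whose divisor is a single place. It is nonzero at every rational point. A line over $\F_2$ has only one nonzero element, so these sections agree at the nodes and glue. Each component carries at most three nodes, so $\omega$ has degree at most $1$ on it. Hence $H^1(Y_2,M)=H^0(Y_2,\omega-M)^*=0$, and the glued section lifts to $\cY$.
\end{proof}

\begin{proposition}\label{conductor}
Let $s\in\Lambda$ be a primitive vector with reduced divisor $D$ on $Y$. Suppose that $cs\equiv u^2\pmod{8\Lambda}$ for an odd integer $c$. Then
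$$\log N_{P_s}\le4g\sum_{p\in S}\log p+3\log\Delta(s).$$
\end{proposition}
\begin{proof}
We estimate the terms of \eqref{fp}. For $p=2$, write $cs=u^2+8v$. The curve $y^2=cs$ has the model $z^2+uz=2v$ in the total space of $M$. Its fibre at $2$ consists of two copies of $Y_2$ crossing transversally at the zeros of $u$, so it is semistable. The integer $c$ is a square in $\Q_2(\sqrt{-1},\sqrt5)$. Hence $P_s$ is semistable over an unramified extension of $\Q_2(\sqrt{-1})$. The field $\Q_2(\sqrt{-1})$ has ramification break $1$, so $\Sw_2(P_s[3])\le2g$ and $f_2(P_s)\le4g$.

Now let $p$ be odd. By Proposition \ref{tower}(iv), wild inertia at $p$ acts trivially on $J_Y[2]$. Lemma \ref{twotorsion} and Subsection \ref{conductors} then give
$$\Sw_p(P_s[2])=\Sw_p(V_D)\le v_p(\Delta(s)).$$
In particular, $f_p(P_s)\le2g+v_p(\Delta(s))$, which suffices for $p\in S$.

Finally let $p\notin S$. Since $s$ is primitive, its restriction to $Y_p$ is nonzero. Let $\sum_xm_xx$ be its divisor over $\ov\F_p$, with all $m_x\ge1$. The nilradical of $\cO_\cD\otimes\ov\F_p$ lies in the kernel of the trace form, so
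$$\sum_x(m_x-1)\le v_p(\Delta(s)).$$
The fibre at $p$ of the model $y^2=s$ is reduced, and its $\delta$-invariant above $x$ is $\lfloor m_x/2\rfloor\le m_x-1$. So the geometric genera of its components add up to at least $\dim J_{C_s}-v_p(\Delta(s))$. These components persist, with multiplicity one, in a resolution of the model. By \cite[Chapter 9]{BLR90}, the same lower bound holds for the abelian rank of the reduction of $J_{C_s}$. Therefore $t_p+u_p\le v_p(\Delta(s))$ for $J_{C_s}$, and hence for its factor $P_s$. This gives $f_p(P_s)\le3v_p(\Delta(s))$.
\end{proof}

\subsection{The endomorphisms of the Prym variety}
Put $n=2k$. As $g$ is large, there is a prime $q$ with $3n/5<q<4n/5$. By \eqref{numerics},
\begin{equation}\label{qrange}
g<q-1,\qquad g<n-2,\qquad q>n-q\ge8h.
\end{equation}
Lemma \ref{chebotarev} provides sections $\ov s_l\in H^0(Y_{p_l},2M)$, for $l=1,2,3$, as follows:
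\begin{itemize}
\item[(1)] $\dv\ov s_1$ is a place of degree $n$;
\item[(2)] $\dv\ov s_2$ is the sum of two places, of degrees $q$ and $n-q$;
\item[(3)] $\dv\ov s_3$ is twice the reduction of $\sigma_1$ plus a place of degree $n-2$.
\end{itemize}
For (2), first choose any place of degree $q$ and then apply the lemma to the remaining class.

In this subsection we put $p=p_2$. For every $s\in\Lambda\otimes\Z_p$ lifting $\ov s_2$, the curve $y^2=s$ is smooth and proper over $\Z_p$, and its special fibre $C_{\ov s_2}$ does not depend on $s$. Let $\mathcal H$ be the part of $H^1_{\rm cris}(C_{\ov s_2}/\Z_p)$ on which the covering involution acts by $-1$. The comparison with de Rham cohomology \cite{BO78} places the Hodge filtration
$$\Fil_s=\{a/y:\ a\in H^0(\cY_{\Z_p},\omega+M)\}$$
inside $\mathcal H$ as a direct summand.

The characteristic polynomial $\chi$ of the Frobenius $\phi$ on $\mathcal H$ is the Weil polynomial of $P_{\ov s_2}$ \cite{KM74}. Let $\chi_1$ be the product, with multiplicities, of those monic irreducible factors of $\chi$ in $\Z[T]$ that are congruent to a power of $T-1$ modulo $2$. Put $\mathcal H_1=\ker\chi_1(\phi)\subseteq\mathcal H$. By Lemma \ref{twotorsion} and Proposition \ref{tower}(iv),
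$$\chi\equiv(T-1)^{2h}\cdot\frac{T^q-1}{T-1}\cdot\frac{T^{n-q}-1}{T-1}\pmod2.$$
Both $q$ and $n-q$ are odd. Hence $\mathcal H_1$ is a direct summand of rank $\deg\chi_1\le2h$.

\begin{lemma}\label{lift}
There is a class in $\Lambda/p^2\Lambda$ lifting $\ov s_2$ such that $\Fil_s\cap\mathcal H_1=0$ for every $s$ in this class.
\end{lemma}
\begin{proof}
Fix one lift $s_0$ and write $s=s_0+p\tau$. The de Rham cohomology groups of the two lifts are identified by the Taylor series of the Gauss--Manin connection of the family $y^2=s_0+\xi\tau$, evaluated at $\xi=p$ \cite{BO78}. Since $p$ is odd, $p^e/e!$ is divisible by $p^2$ for all $e\ge2$. So, in terms of the curve $y^2=s_0$, the image of $\Fil_s$ in $\mathcal H/p^2\mathcal H$ consists of the classes
\begin{equation}\label{taylor}
\Big[\frac ay\Big]-\frac p2\Big[\frac{a\tau}{y^3}\Big].
\end{equation}
It depends only on the image of $\tau$ in $H^0(Y_p,2M)$.

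Fix $v\in\mathcal H_1/p^2\mathcal H_1$ that is nonzero modulo $p$, and suppose that $v$ has the form \eqref{taylor} both for $\tau$ and for $\tau'$. The reduction of $v$ determines a nonzero $a\in H^0(Y_p,\omega+M)$. On the special fibre, the class of $a(\tau-\tau')/y^3$ then lies in the Hodge filtration. So it is orthogonal to $b/y$ for every $b\in H^0(Y_p,\omega+M)$. We compute the cup product by residues at the ramification points, where $y$ is a local parameter and the poles have order at most two. This gives
\begin{equation}\label{residue}
\sum_{x\in\ov D(\ov\F_p)}\frac{ab\,(\tau-\tau')}{(d\ov s_2)^2}(x)=0\qquad\text{for all }b,
\end{equation}
where $\ov D=\dv\ov s_2$.

The sum in \eqref{residue} comes from a perfect pairing between $H^0(\ov D,2\omega+2M)$ and $H^0(\ov D,2M)$. If $ab$ vanishes on $\ov D$, then $ab/\ov s_2$ lies in $H^0(Y_p,2\omega)$. So the restrictions of the products $ab$ to $\ov D$ form a space of dimension at least
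$$(k+h-1)-(3h-3)=k-2h+2.$$
The image of $H^0(Y_p,2M)$ in $H^0(\ov D,2M)$ has codimension $h$. Hence \eqref{residue} imposes at least $k-3h+2$ independent linear conditions on $\tau-\tau'$.

Thus a given $v$ occurs for a proportion at most $p^{-(k-3h+2)}$ of all $\tau\in H^0(Y_p,2M)$. There are at most $p^{4h}$ choices of $v$, and $k\ge100h$. So for some $\tau$ no such $v$ occurs. This $\tau$ has the required property, because a nonzero intersection of two direct summands contains a vector that is nonzero modulo $p$.
\end{proof}

\begin{proposition}\label{simple}
Suppose that $s\in\Lambda$ reduces to $\ov s_1$ modulo $p_1$ and lies in the class of Lemma \ref{lift}. Then $\End(P_{s,\ov\Q})=\Z$.
\end{proposition}
\begin{proof}
Write $P=P_s$. The divisor $D$ of $s$ on $Y$ is reduced, and its closure is \'etale at $p_1$ and $p_2$. The image of $G_\Q$ in the group of permutations of $D(\ov\Q)$ contains an $n$-cycle and an element of cycle type $(q,n-q)$. It is therefore transitive and contains a $q$-cycle, with $n/2<q\le n-3$. Such a group is primitive, and it contains $A_n$ by Jordan's theorem. By Lemma \ref{twotorsion} and Proposition \ref{tower}(iv), the composition factors of $P[2]$ are one copy of $V_D$ and trivial modules.

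We first show that $P$ is simple over $\Q$. If not, then $P$ has a nonzero quotient $B$ over $\Q$ such that all composition factors of $B[2]$ are trivial. The variety $B$ has good reduction at $p$. Its Weil polynomial divides $\chi$ and is congruent to a power of $T-1$ modulo $2$, so it divides $\chi_1$. The embedding $H^1_{\rm dR}(B/\Q_p)\to\mathcal H\otimes\Q_p$ respects Frobenius and the Hodge filtration. Its image therefore lies in $\mathcal H_1\otimes\Q_p$. A suitable multiple of a nonzero invariant differential on $B$ now gives a nonzero element of $\Fil_s\cap\mathcal H_1$. This contradicts Lemma \ref{lift}.

Let $\mathcal T=T_2(P)\otimes\ov\Q_2$, a space of dimension $2g$. Let $U$ be an open normal subgroup of $G_\Q$ of index prime to $q$. Its image in $S_n$ is nontrivial and normalized by $A_n$, so it contains $A_n$. Hence $V_D$ is absolutely irreducible under $U$, and $\mathcal T$ has an irreducible $U$-constituent of dimension at least $n-2>g$. We conclude:
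\begin{itemize}
\item[$(*)$] $\mathcal T$ is not a direct sum of two or more $U$-stable subspaces of equal dimension.
\end{itemize}

Let $\mathcal E=\End(P_{\ov\Q})\otimes\Q$, and let $\mathcal Z$ be its centre. Then $\mathcal Z$ is a product of at most $g$ fields. Each of them is totally real or CM, with maximal totally real subfield of degree at most $g$. By \eqref{qrange}, the order of $\operatorname{Aut}(\mathcal Z)$ is prime to $q$. So $(*)$ applies to the kernel $U$ of the action of $G_\Q$ on $\mathcal Z$. Since $P$ is simple over $\Q$, the group $G_\Q$ permutes the factors of $\mathcal Z$ transitively. The eigenspaces of $\mathcal Z$ in $\mathcal T$ therefore all have the same dimension, and they are $U$-stable. Hence $\mathcal Z=\Q$.

Thus $\mathcal E$ is central simple over $\Q$, say of dimension $b^2$. Its action on $\operatorname{Lie}(P_\C)$ shows that $b\le g$. By the Skolem--Noether theorem, an automorphism of $\mathcal E$ of order $q$ would be conjugation by some $x\notin\Q$ with $x^q=c\in\Q^*$. The polynomial $T^q-c$ is either irreducible or the product of a linear factor and an irreducible factor of degree $q-1$. So the minimal polynomial of $x$ would have degree at least $q-1>b$, which is impossible. Hence $(*)$ also applies to the kernel $U$ of the action of $G_\Q$ on $\mathcal E$. This group commutes with $\mathcal E\otimes\ov\Q_2\cong M_b(\ov\Q_2)$, so $\mathcal T$ is a sum of $b$ stable subspaces of equal dimension. Therefore $b=1$.
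\end{proof}

\subsection{The bound on $N_g$}
For the statement about Galois images we use a theorem of Hall \cite{Ha11}. Let $A/\Q$ be a principally polarized abelian variety of dimension $g$ with $\End(A_{\ov\Q})=\Z$. If $A$ has semistable reduction of toric rank one at some prime, then $\Gal(\Q(A[\ell])/\Q)\cong{\rm GSp}_{2g}(\F_\ell)$ for all but finitely many primes $\ell$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every $g\ge1$, there exists a principally polarized abelian variety $A/\Q$ of dimension $g$ with the following properties:
\begin{itemize}
\item[\rm(i)] $N_A\le C^g$;
\item[\rm(ii)] $\End(A_{\ov\Q})=\Z$, so that $A$ is absolutely simple;
\item[\rm(iii)] $\Gal(\Q(A[\ell])/\Q)\cong{\rm GSp}_{2g}(\F_\ell)$ for all but finitely many primes $\ell$.
\end{itemize}
In particular, $N_g\le C^g$ for all $g$, and $\mathcal N$ is finite.
\end{theorem}
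\begin{proof}
Varieties satisfying (ii) and (iii) exist in every dimension: take an elliptic curve with a prime of multiplicative reduction, or a suitable hyperelliptic Jacobian (see \cite{Za00} and Kowalski's appendix to \cite{Ha11}). After enlarging $C$, we may therefore assume that $g$ is large.

Put $Q=8p_1p_2^2p_3$, which does not depend on $g$. By the Chinese Remainder Theorem and Proposition \ref{small}, there is $s\in\Lambda$ with $\|s\|^2\ll g$ such that
$$s\equiv u^2\pmod8,\qquad s\equiv\ov s_1\pmod{p_1},\qquad s\equiv\ov s_3\pmod{p_3},$$
and such that $s$ lies in the class of Lemma \ref{lift} modulo $p_2^2$. Write $s=cs'$ with $c$ a positive integer and $s'$ primitive. Then $c$ is prime to $Q$. The variety $P=P_{s'}$ has dimension $g$ and is a quadratic twist of $P_s$. So $\End(P_{\ov\Q})=\Z$ by Proposition \ref{simple}. Since $\Delta(s')=\Delta(s)$, Propositions \ref{conductor} and \ref{disc} give
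$$\log N_P\ll g+\log\Delta(s)\ll g.$$

By the choice of $\ov s_3$, the reduction of $y^2=s'$ at $p_3$ is geometrically irreducible, and its only singularity is one node. As $J_Y$ has good reduction at $p_3$, the variety $P$ is semistable there with toric rank one.

Finally, by Subsection \ref{prym} and Proposition \ref{tower}(iv), the kernel of the natural polarization of $P$ is a symplectic $\F_2$-space on which $G_\Q$ acts through a $2$-group. If $W$ is a stable isotropic subspace with $W\ne W^\perp$, then $W^\perp/W$ contains a nonzero fixed vector, and we can enlarge $W$. So there is a stable Lagrangian subspace $W$. The quotient $A=P/W$ is principally polarized over $\Q$. Being isogenous to $P$, it satisfies (i) and (ii), and (iii) follows from Hall's theorem.
\end{proof}

\end{document}
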